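\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dlog}{dlog}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Singularities of the smoothable component]{Singularities of the smoothable component of the Hilbert scheme of points on a threefold}
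\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14C05, 14B05, Secondary: 14F10, 14F18}
\keywords{Hilbert schemes of points, rational singularities, vanishing cycles, higher multiplier ideals, log canonical thresholds.}

\begin{abstract}
We prove that the smoothable component of the Hilbert scheme of $n$ points on a smooth complex threefold is normal and Gorenstein, with rational singularities, for every $n\leq 31$. On affine space its canonical bundle is the inverse determinant of the tautological bundle. Taken together, these statements are false for every $n\geq 32$.

The Hodge theory of vanishing cycles turns the problem into a question about the ideal generated by alternating polynomials in $n$ points of $\C^3$. We show that the log canonical threshold of this ideal is greater than one exactly when $n\leq 31$.
\end{abstract}
\maketitle

\section{Introduction}

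Let $X$ be a smooth quasi-projective complex variety, and let $\Hilb^n(X)$ be the Hilbert scheme of $n\geq 2$ points on $X$. Its \emph{smoothable component} is the closure, with the reduced structure, of the locus of $n$ distinct points. On a surface, the whole Hilbert scheme is smooth by a theorem of Fogarty \cite{Fo}. In higher dimensions, Haiman conjectured that the smoothable component is still normal and Cohen-Macaulay; see \cite[\S5.2]{Ha} and the introduction of \cite{JRS}. Recently, counterexamples to Haiman's conjectures have been announced in every dimension greater than two \cite{Er}, and the smoothable component of $\Hilb^{10}(\A^9)$ has been shown not to be Gorenstein \cite{NG}.

For threefolds, this leaves the problem of finding out how far the good behavior extends. Katz \cite{Ka} described the singularities for $n=4$. By computing local equations, Hu \cite{Hu} proved that $\Hilb^n(X)$ is normal and Gorenstein for $n\leq 7$ and has rational singularities for $n\leq 6$; he expected rational singularities for $n=7$ as well. Several further classes of singular points are described by linkage in \cite{JRS}.

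\subsection{The main result}
Write $H$ for the smoothable component of $\Hilb^n(\A^3)$, and $\cA$ for the tautological bundle, whose fiber at $[Z]$ is $H^0(Z,\cO_Z)$.

\begin{thm}\label{thm: main}
Let $X$ be a smooth quasi-projective complex threefold.
\begin{enumerate}
\item If $n\leq 31$, the smoothable component of $\Hilb^n(X)$ is normal and Gorenstein, and has rational, hence canonical, singularities.
\item The variety $H$ has rational singularities and canonical sheaf $\omega_H\cong(\det\cA)^{-1}$ if and only if $n\leq 31$.
\end{enumerate}
\end{thm}

The case $n=7$ confirms Hu's expectation. The scheme $\Hilb^n(\A^3)$ is irreducible for $n\leq 11$ \cite{DJNT} and reducible for $n\geq 78$ \cite{Ia}. We neither use nor prove that it is irreducible or reduced. For $n\geq 32$, part (2) says that at least one of two properties fails, and we do not decide which.

\subsection{Alternating polynomials}
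Let $p_1,\dots,p_n$ be points of $\A^3$. For a set $B$ of $n$ monomials in $x,y,z$, put
\[
\Delta_B=\det\bigl(m(p_i)\bigr)_{m\in B,\;1\leq i\leq n}.
\]
These determinants span the alternating polynomials on $(\A^3)^n$. Let $J_n$ be the ideal that they generate. Theorem \ref{thm: main} is a consequence of the next two results.

\begin{thm}\label{thm: criterion}
The variety $H$ has rational singularities and $\omega_H\cong(\det\cA)^{-1}$ if and only if $\lct(J_n)>1$.
\end{thm}

Here rational singularities are understood to be normal. The threshold only sees a resolution of $H$, and the point is to get information about $H$ itself. For this we use the Hodge module of vanishing cycles on the Hilbert scheme, first studied by Dimca and Szendr\H{o}i \cite{DS}, and the higher multiplier ideals of Saito \cite{Sa16} and Schnell-Yang \cite{SY}.

\begin{thm}\label{thm: lct}
One has $\lct(J_n)>1$ if and only if $n\leq 31$.
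\end{thm}

Related thresholds appear in Scala's work on isospectral Hilbert schemes of surfaces \cite{Sc}, and in the theory of Gibbs stability \cite{Fu}.

To prove Theorem \ref{thm: lct}, we pass a surface through the $n$ points. A valuation violating the inequality can then be replaced by one for which the points are independent copies of a single point of a degenerating surface. This is an algebraic version of the Kac-Rice formula for moments. Next we enlarge the resulting cluster by a weighted dilation, as in the scaling arguments for oscillatory integrals \cite{Du}. The points become generic points of a curve or a surface $Y\subseteq\A^3$. It then remains to find $31$ polynomials of small weight whose nonzero linear combinations are all log canonical along $Y$. This is done in \S\ref{sec: linear systems}.

\section{Vanishing cycles on the Hilbert scheme}

\subsection{Orders of differential forms}\label{sec: orders}
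We use the following standard formalism; compare \cite{MN,Te}. Let $v$ be a divisorial valuation on a finitely generated field $E/\C$, with valuation ring $\cO_v$. The forms $\dlog u$, for $u\in E^\times$, generate an $\cO_v$-lattice in $\Omega^1_{E/\C}$. One gets a basis by applying $\dlog$ to any element of positive value and to units lifting a transcendence basis of the residue field. Using the exterior powers of this lattice, every differential form $\alpha$ has an order $v(\alpha)$, and
\[
v(\alpha\wedge\beta)\geq v(\alpha)+v(\beta).
\]
If $v$ has a center on a smooth model, the order of a local volume form is the log discrepancy of $v$, and so is positive.

Suppose that $v$ is nontrivial on a subfield $K$. Its restriction to $K$ is again divisorial. By the description of a basis, the lattice of $K$ generates a direct summand of the lattice of $E$, and so orders do not depend on the field in which they are computed. We write $v(\alpha\mid K)$ for the order of a relative form in the quotient lattice. If $\Omega_K$ is a nonzero form of top degree on $K$, then
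\[
v(\Omega_K\wedge\alpha)=v(\Omega_K)+v(\alpha\mid K).
\]

Let $dp=d^3p_1\wedge\dots\wedge d^3p_n$ be the standard volume form on $(\A^3)^n$. The condition $\lct(J_n)>1$ says that
\begin{equation}\label{eqn: goal}
v(dp)>v(J_n)
\end{equation}
for every divisorial valuation with a center on $(\A^3)^n$.

\subsection{The potential}
Let $M$ be the quotient by $\mathrm{GL}_n$ of the set of triples $(X_1,X_2,X_3)$ of $n\times n$ matrices together with a cyclic vector. It is a smooth variety, and $\Hilb^n(\A^3)$ is the scheme-theoretic critical locus of the function
\[
f=\operatorname{tr}\bigl(X_1[X_2,X_3]\bigr)
\]
on $M$; see \cite{DS,BBS}. The bundle $\cA$ is defined on all of $M$, and the exact sequence
\[
0\to\End\cA\to(\End\cA)^{\oplus 3}\oplus\cA\to T_M\to 0
\]
shows that $\dim M=2n^2+n$ and $\omega_M\cong(\det\cA)^{-1}$. Put $L=\omega_M|_H$.

Let $U\subseteq H$ be the locus of distinct points, and let $\tilde U\subseteq(\A^3)^n$ be its $S_n$-covering. Let $H_B\subseteq H$ be the open set on which $B$ is a basis of $\cA$, and let $e_B$ be the corresponding generator of $L$ on $H_B$. Evaluation trivializes $\cA$ on $\tilde U$, and both $dp$ and $\Delta_B$ are alternating. We therefore have an isomorphism
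\begin{equation}\label{eqn: iso}
L|_U\cong\omega_U,\qquad e_B\mapsto dp/\Delta_B.
\end{equation}
It makes $L$ into a sheaf of rational forms on $H$.

The complement of $\tilde U$ has codimension three. Hence $\pi_1(U)=S_n$, and all units on $\tilde U$ are constant. In particular, \eqref{eqn: iso} is unique up to a scalar, and the line bundle on $U$ defined by the sign character is nontrivial.

\subsection{Higher multiplier ideals}
Let $(\cM,F)$ be the filtered right $\mathcal{D}$-module obtained by pushing $\omega_M$ forward along the graph of $f$, and let $V_\bullet\cM$ be its $V$-filtration. The quotient $\gr^V_0\cM$ underlies the mixed Hodge module of unipotent vanishing cycles; let $W_\bullet$ be its weight filtration. We need two facts from \cite[\S3.1, \S3.4 and \S4.2]{SY}. Put $q=k-\dim M$.
\begin{enumerate}
\item There are ideal sheaves $W_\ell\cI_{k,0}\subseteq\cI_{k,0}\subseteq\cO_M$ with $\gr^F_qV_0\cM=\omega_M\otimes\cI_{k,0}$, where $W_\ell\cI_{k,0}$ is the preimage of $\gr^F_qW_\ell\gr^V_0\cM$. In particular, there is a surjection
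\begin{equation}\label{eqn: surjection}
\omega_M\otimes W_\ell\cI_{k,0}\to\gr^F_q\gr^W_\ell\gr^V_0\cM.
\end{equation}
\item On an open set where the minimal exponent of $f$ equals the integer $k$, one has $\cI_{k,0}=\cO_M$, and $F_q$ is the first nonzero step of the Hodge filtration on $\gr^V_0\cM$.
\end{enumerate}

\begin{prop}\label{prop: adjunction}
Let $\pi\colon\tilde H\to H$ be a resolution of singularities, and let $k=n^2-n$. For a suitable integer $\ell$, one has
\[
\pi_*\omega_{\tilde H}=W_\ell\cI_{k,0}\cdot L\subseteq L
\]
as sheaves of rational forms on $H$.
\end{prop}

\begin{proof}
Along $U$, the critical scheme of $f$ is smooth of codimension $2k$. There $f$ is locally a sum of $2k$ squares, and its minimal exponent is $k$. So near $U$, the Hodge module $\gr^V_0\cM$ is pure, of some weight $\ell$, and is given by a local system of rank one on $U$. Let $P$ be the associated line bundle.

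By (2), the surjection \eqref{eqn: surjection} induces an isomorphism $L|_U\cong\omega_U\otimes P$. Comparing with \eqref{eqn: iso}, we see that $P$ is trivial. The local system is therefore not the sign character, and so it is trivial. After rescaling, the isomorphism is the one in \eqref{eqn: iso}.

Let $\cP$ be the summand of $\gr^W_\ell\gr^V_0\cM$ with strict support $H$. Up to a Tate twist, it is the intersection complex of $H$. By Saito's theorem \cite{Sa91}, its first nonzero Hodge piece is $F_q\cP=\pi_*\omega_{\tilde H}$. From \eqref{eqn: surjection} we obtain a surjection
\[
\omega_M\otimes W_\ell\cI_{k,0}\to\pi_*\omega_{\tilde H},
\]
which near $U$ is restriction to $U$ followed by \eqref{eqn: iso}. Sections of the target are determined by their restriction to $U$, and so the image is $W_\ell\cI_{k,0}\cdot L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
The morphisms from $H$ and from $(\A^3)^n$ to $\Sym^n\A^3$ are proper. So a divisorial valuation $v$ has a center on $(\A^3)^n$ if and only if its restriction to $\C(H)$ has a center on $H$. If that center lies in $H_B$, then $v(J_n)=v(\Delta_B)$, because the ratios $\Delta_{B'}/\Delta_B$ are regular on $H_B$. Thus \eqref{eqn: goal} holds for all $v$ if and only if each $dp/\Delta_B$ is regular on $\pi^{-1}(H_B)$. By Proposition \ref{prop: adjunction},
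\[
\lct(J_n)>1\iff\pi_*\omega_{\tilde H}=L.
\]

Suppose that this holds. We argue as in \cite[\S4.2]{SY}. A local generator of $L$ gives a morphism $\cO_{\tilde H}\to\omega_{\tilde H}$. By Grauert-Riemenschneider vanishing, the composition
\[
\cO_H\to\mathbf{R}\pi_*\cO_{\tilde H}\to\mathbf{R}\pi_*\omega_{\tilde H}=L
\]
is an isomorphism. By Kov\'acs' criterion \cite[Theorem 1]{Ko}, such a splitting implies that $H$ is normal with rational singularities. Then $\omega_H=\pi_*\omega_{\tilde H}=L$.

Conversely, if $H$ has rational singularities and $\omega_H\cong L$, then $\pi_*\omega_{\tilde H}\cong L$. Since \eqref{eqn: iso} is unique up to a scalar, the two sheaves of forms are equal.
\end{proof}

\section{Linear systems of small weight}\label{sec: linear systems}

\subsection{Statement}
In this section we work over an algebraically closed field $k$ of characteristic zero. Give $x,y,z$ the weights $a\geq b\geq 1$, in this order, with $\wt z=1$. Put $s=a+b+1$. The weight of a polynomial is the largest weight of its monomials, and $r_+=\max(r,0)$.

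Let $Y\subseteq\A^3$ be an irreducible curve or surface on which $z$ is not constant. Call a polynomial \emph{bad} if it vanishes to order at least two along $Y$ and, when $Y$ is a curve, its quadratic part in the two normal directions is degenerate. In every finite-dimensional space of polynomials, the bad ones form a closed cone $\cB$. A polynomial that is not bad defines a reduced divisor with normal crossings, possibly empty, at the generic point of $Y$. A vector space of polynomials is \emph{good} if it has no nonzero bad element.

Go through the monomials in $y,z$ by increasing weight, and keep those that are linearly independent on $Y$ of the earlier ones. Call the resulting sequence $\Sigma$, let $c$ be the weight of its $31$st term, and put
\[
N=\sum_{m\in\Sigma}\bigl((a-\wt m)_++(b-\wt m)_++(1-\wt m)_+\bigr).
\]
We say that $Y$ is \emph{nondegenerate} if, on $Y$, the function $y$ is not a polynomial in $z$ of weight at most $b$, and $x$ is not a polynomial in $y,z$ of weight at most $a$. Such a $Y$ does not lie in a plane.

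\begin{prop}\label{prop: good}
Suppose that either $a=c$, or $a<c$ and $Y$ is nondegenerate. Then there is a good space with a basis $h_1,\dots,h_{31}$ such that
\begin{equation}\label{eqn: gain}
\sum_{i=1}^{31}(s-\wt h_i)>N.
\end{equation}
\end{prop}

It is convenient to use the function
\[
\gamma(\beta)=s-\beta-(a-\beta)_+-(b-\beta)_+-(1-\beta)_+.
\]
Thus $\gamma(0)=0$, and $\gamma(\beta)=\min(\beta+1,\,b+1,\,s-\beta)$ for $\beta\geq 1$.

If $a=c$, take the first $31$ terms of $\Sigma$. Their span is good, and the two sides of \eqref{eqn: gain} differ by $\sum\gamma(\wt h_i)>0$. From now on, we assume that $a<c$ and that $Y$ is nondegenerate.

\subsection{Polynomials that are linear in $x$}\label{sec: linear in x}
Let $F$ generate the kernel of $k[y,z]\to k[Y]$, and put $d=\wt F$, with $d=\infty$ if $F=0$. Nondegeneracy gives $d>b$. Since a finite $d$ is the weight of a monomial, we have $d\geq 3$ if $b\geq 2$. If $b<2$, then either $d=2$ or $d\geq b+1$.

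Let $\Lambda$ be the space with basis $\Sigma\cup x\Sigma\cup F\Sigma\cup xF\Sigma$, omitting the last two sets if $F=0$. It is good. Indeed, take a nonzero element
\[
h=A_0+xB_0+F(A_1+xB_1),\qquad A_i,B_i\in\operatorname{span}\Sigma.
\]
If $B_0\neq 0$, then $\partial h/\partial x$ does not vanish on $Y$. If $B_0=0\neq A_0$, then $h$ does not vanish on $Y$. Otherwise $h=F(A_1+xB_1)$, and at the generic point of $Y$ the second factor is a unit or is transverse to $F$.

Let $h_1,\dots,h_{31}$ be the lightest elements of this basis. At most $30$ terms of $\Sigma$ contribute to $N$, and $\Sigma$ is part of the basis. Therefore
\begin{equation}\label{eqn: gamma}
\sum(s-\wt h_i)-N\geq\sum\gamma(\wt h_i).
\end{equation}
If every $h_i$ has weight at most $s$, the right side is positive and we are done. So assume the contrary. Then the $h_i$ include all basis elements of weight at most $s$, and they are the $31$ basis elements with the largest values of $\gamma$.

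Let $R(D)$ be the number of monomials in $y,z$ of weight at most $D$. The number of elements of $\Sigma\cup F\Sigma$ of weight at most $D$ is $R(D)-R(D-2d)$. Let $m_0$ be a monomial in $y,z$ with $b\leq\wt m_0\leq d$. Then the basis of $\Lambda$ has at least as many elements of weight at most $D$ as there are such monomials divisible by neither $x^2$ nor $m_0^2$, with equality for $D\leq b$. Since $\gamma$ is nonincreasing on $[b,\infty)$, it follows that
\[
\sum\gamma(\wt h_i)\geq\Gamma(B):=\sum_{m\in B}\gamma(\wt m)
\]
for every set $B$ of $31$ monomials divisible by neither $x^2$ nor $m_0^2$.

The table lists the sets that we use. An entry $e$ in the column of $m$ means that $B$ contains $m,mz,\dots,mz^{e-1}$. The last column gives $\Gamma(B)$ at the indicated value of $a$.
\[
{\small\setlength{\arraycolsep}{3.5pt}
\begin{array}{l|c|ccccccccc|c|c}
\text{range}&m_0&1&y&y^2&y^3&y^4&x&xy&xy^2&xy^3&\text{at}&\Gamma(B)\\\hline
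b\geq3&y&10&8&0&0&0&8&5&0&0&a=b=3&15\\
2\leq b<3&z^3&6&6&5&2&0&6&4&2&0&a=b&14b-27\\
b<2\leq a,\ d\geq b+1&yz&8&6&2&2&1&6&4&2&0&a=2&2b-3\\
b<2\leq a,\ d\geq b+1&yz&7&6&2&2&2&5&4&2&1&a=2&8-5b\\
b<2=d,\ a\geq b+1&z^2&4&4&4&4&2&4&4&4&1&a=b+1&5-3b
\end{array}}
\]
Every term of $\Gamma(B)$ is nondecreasing in $a$, and in the first row also in $b$. So the last column is a lower bound throughout the range. It is positive in the first two rows, and for each $b$ it is positive in the third or the fourth.

In the last row, $F$ is one of the $h_i$, has weight $2$, and does not contribute to $N$. So \eqref{eqn: gamma} improves by $a-2\geq b-1$, and the total is at least $4-2b>0$.

Two cases remain: either $a<2$, or $b<2\leq a<b+1$ and $d=2$. In both, only the terms $1,z,y$ of $\Sigma$ can have weight less than $a$. For the rest of the proof we may therefore assume that
\begin{equation}\label{eqn: range}
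0\leq a-b<1,\qquad N=3a+b-1.
\end{equation}

\subsection{Quartics}
Order the monomials by weight, and break ties lexicographically with $x>y>z$. For a space of polynomials $\Lambda$, let $\Lambda_D$ be the subspace of elements of weight at most $D$.

\begin{lemma}\label{lemma: omit}
Let $\Lambda$ be finite-dimensional, and let $O$ be a set of leading monomials of $\Lambda$. Suppose that for every $D$,
\[
\dim(\cB\cap\Lambda_D)\leq\#\{m\in O\mid\wt m\leq D\}.
\]
Then $\Lambda$ contains a good space with a basis $(h_m)$, indexed by the leading monomials $m\notin O$ of $\Lambda$, such that $\wt h_m\leq\wt m$.
\end{lemma}

\begin{proof}
Choose the $h_m$ in increasing order. Let $V$ be the span of those already chosen, and let $D=\wt m$. Then $\dim V+\dim(\cB\cap\Lambda_D)<\dim\Lambda_D$, and we can take $h_m\in\Lambda_D$ outside $V+(\cB\cap\Lambda_D)$.
\end{proof}

Let $S_4$ be the space of polynomials of degree at most four, and let $I_2$ be the space of polynomials of degree at most two vanishing on $Y$. We call $Y$ a twisted cubic if its closure in $\mathbb{P}^3$ is one.

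\begin{lemma}\label{lemma: quartics}
If $Y$ is not a twisted cubic, then $\dim I_2\leq 2$, and the bad elements of $S_4$ are the squares of elements of $I_2$. If $Y$ is a twisted cubic, then $\dim I_2=3$, and the bad elements of $S_4$ are these squares and the multiples of one quartic $T\in\Sym^2I_2$.
\end{lemma}

\begin{proof}
As $Y$ is not planar, this is clear when $Y$ is a surface. Let $Y$ be a curve. An irreducible surface of degree at most four can only be singular along a curve of degree at most three, as one sees on a general plane section. So if $Y$ is not a twisted cubic, every element of $S_4$ that is singular along $Y$ is a product of two elements of $I_2$. If these are independent, then $Y$ has degree four and is their complete intersection. In that case $\dim I_2=2$ and the product is not bad.

For a twisted cubic, it is classical that the quartics singular along $Y$ form the space $\Sym^2I_2$. The kernel of the map from $I_2$ to the conormal space at $p$ is spanned by the cone $Q_p$ with vertex $p$, and these cones form a smooth conic in $\mathbb{P}(I_2)$. An element $q\in\Sym^2I_2$ is degenerate modulo $Q_p$ exactly when its adjugate vanishes at $Q_p$. So $q$ is bad if and only if its adjugate is zero or is an equation of the conic. In the first case $q$ is a square, and in the second it is unique up to a scalar.
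\end{proof}

Choose a basis $Q_1,\dots,Q_r$ of $I_2$ with leading monomials $m_1<\dots<m_r$, and put $d_i=\wt m_i$. The $m_i$ are quadratic, because $Y$ is nondegenerate. The squares of weight at most $D$ form a cone of dimension $\#\{i\mid 2d_i\leq D\}$.

The $35$ monomials of $S_4$ have total weight $35s$. Suppose that Lemma \ref{lemma: omit} applies to $S_4$ and a set $O$ of four quartic monomials, with product $x^{o_1}y^{o_2}z^{o_3}$. By \eqref{eqn: range}, the left side of \eqref{eqn: gain} then exceeds $N$ by at least
\begin{equation}\label{eqn: excess}
\sum_{m\in O}\wt m-(7a+5b+3)=(o_1-7)(a-b)+(4-o_3)(b-1)+1.
\end{equation}

\smallskip\noindent\emph{Case 1: $r\leq 2$.}
Let $O$ consist of $x^4$, $x^3y$, the $m_i^2$, and further monomials in $x,y$ if necessary. Then $o_1\geq 7$. Moreover $o_3\leq 4$, so that \eqref{eqn: excess} is positive, unless $m_1=z^2$ and $z$ divides $m_2$. In that case the quadratic part of $Q_1$ is a multiple of $z^2$. The complete intersection of $Q_1$ and $Q_2$ contains no line at infinity, so the quadratic part of $Q_2$ is not divisible by $z$. Hence $d_2\geq 2b$, and the total weight of $O$ is at least $7a+5b+4$.

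\smallskip\noindent\emph{Case 2: $r=3$ and $m_1\neq z^2$.}
If $(m_1,m_2,m_3)=(y^2,xy,x^2)$, take $O=\{z^4,x^2y^2,x^3y,x^4\}$. Lemma \ref{lemma: omit} applies because $\wt T\geq 4$, and \eqref{eqn: excess} is positive.

Otherwise the six products $m_im_j$ are distinct, and so $\wt T\geq 2d_1$. Let $O$ consist of the $m_i^2$ together with $x^4$, or with $x^3y$ if $m_3=x^2$. Some $m_i$ is divisible by $x$, and therefore $o_1\geq 6$. Also $o_3\leq 4$. So \eqref{eqn: excess} is at least $1-(a-b)>0$.

\smallskip\noindent\emph{Case 3: $r=3$ and $m_1=z^2$.}
If $a=b=1$, any four quartic monomials will do. So assume that $a>1$. Here we need one quintic, and we put
\[
\Lambda=S_4\oplus k\cdot zQ_1^2.
\]
The additional leading monomial is $z^5$. We have $d_1=2$ and $d_2\geq b+1$. The quadratic parts of the $Q_i$ cut out a plane section of a twisted cubic, which is finite and curvilinear. So they are not all divisible by $z$, and they do not all lie in $k[y,z]$. This gives $d_3\geq\max(2b,a+1)$. We claim that
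\begin{equation}\label{eqn: dimensions}
\dim(\cB\cap\Lambda_D)\leq
\begin{cases}
0&\text{if }D<4,\\
1&\text{if }D<\min(5,2d_2),\\
2&\text{if }D<2d_3,\\
3&\text{for all }D.
\end{cases}
\end{equation}
The first two lines follow from Lemma \ref{lemma: quartics}, because $\Lambda_D\subseteq S_4$ for $D<5$.

For the other two, we first show that $\cB\cap\Lambda$ lies in $S_4$ near $Q^2$, whenever $Q\in I_2$ defines a smooth projective quadric. The cone $\cB\cap\Lambda$ is defined in the seven-dimensional space $\Sym^2I_2\oplus k\cdot zQ_1^2$ by the vanishing of the discriminant of the normal quadratic part. Up to a nonzero factor, the differential of this equation at $Q^2$ is the reduction of the quadratic part modulo $Q$.

Complete $Q,Q_1$ to a basis $Q,Q_1,Q'$ of $I_2$. Let $\varphi\in k(Y)$ be the ratio of $Q'$ and $Q_1$ in the conormal space modulo $Q$. After dividing by $Q_1^2$, the image of the differential is spanned by $1,\varphi,\varphi^2,z$. The function $\varphi$ has degree two, being the projection of the conic $\{Q_p\}$ from the point $Q$. The function $z$ has degree one: the quadric $Q_1=z^2+(\text{linear terms})$ is a cone, and $z$ is the coordinate on the conic obtained by projecting $Y$ from its vertex. So the four functions are linearly independent. The tangent space at $Q^2$ therefore has dimension three, and near $Q^2$ the cone $\cB\cap\Lambda$ consists only of squares.

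Now a component of $\cB\cap\Lambda_D$ violating one of the last two lines of \eqref{eqn: dimensions} cannot lie in the hyperplane $S_4$, and so it meets $S_4$ in codimension one. It then contains the squares of all members of $\langle Q_1,Q_2\rangle$, or of all members of $I_2$. A general member of either is smooth, which is a contradiction. This proves \eqref{eqn: dimensions}.

We can now apply Lemma \ref{lemma: omit} to the set $O$ consisting of $z^4$, the lighter of $z^5$ and $y^2z^2$, the heavier of $y^4$ and $x^2z^2$, and the monomials $x^3y$ and $x^4$. The left side of \eqref{eqn: gain} exceeds $N$ by at least
\[
\sum_{m\in O}\wt m-(7a+5b+8)=\min(1,2b-2)+(2a+2-4b)_+,
\]
which is positive because $a>1$. The proof of Proposition \ref{prop: good} is complete.\qed

\section{The log canonical threshold}

In \S\S\ref{sec: independent}--\ref{sec: estimate} we take $n=31$ and write $J=J_{31}$. We assume that \eqref{eqn: goal} fails for some divisorial valuation $v$, and derive a contradiction.

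\subsection{Reduction to independent points}\label{sec: independent}
For any valuation for which the $p_i$ are integral, the minimum $v(J)$ of the $v(\Delta_B)$ is attained by a set $B$ of monomials of degree less than $n$. Indeed, the three coordinates generate a subalgebra of $\cO_v^n$ that is free of rank $n$. Its reduction is an $n$-dimensional algebra, and so is spanned by monomials of degree less than $n$. Now apply Nakayama's lemma.

Let $G$ be the affine space of polynomials $g$ of degree less than $n$. Let $\Omega_G$ be its volume form, and put $K=\C(G)$. Let $\cS\subseteq G\times\A^3$ be the universal surface. Its generic fiber $\cS_K$ is smooth and geometrically irreducible, and carries the relative two-form $\omega=\operatorname{Res}(dx\wedge dy\wedge dz/g)$. On the function field of $\cS_K^n$, consider
\[
\Theta=\Omega_G\wedge\omega_1\wedge\dots\wedge\omega_n,
\]
where $\omega_i$ comes from the $i$th factor. Solving the equations $g(p_i)=0$ for the coefficients of the monomials in $B$, we get
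\begin{equation}\label{eqn: Theta}
\Theta=\pm\,\Omega_{B^c}\wedge dp/\Delta_B,
\end{equation}
where $\Omega_{B^c}$ is the product of the differentials of the other coefficients.

Choose $B$ with $v(\Delta_B)=v(J)$. Extend $v$ by making those other coefficients units with algebraically independent residues. By Cramer's rule, $g$ is then integral, and \eqref{eqn: Theta} gives $v(\Theta)=v(dp)-v(J)\leq 0$. The restriction of $v$ to $K$ is nontrivial, because $\Theta$ is regular on the smooth variety $\cS_K^n$. By \S\ref{sec: orders},
\[
0\geq v(\Theta)\geq v(\Omega_G)+\sum_{i=1}^nv(\omega_i\mid K).
\]
Restricting $v$ to a factor for which $v(\omega_i\mid K)$ is smallest, we obtain a divisorial valuation $v_0$ on $K(\cS_K)$ with
\begin{equation}\label{eqn: one factor}
v_0(\Omega_G)+n\,v_0(\omega\mid K)\leq 0.
\end{equation}

Let $R$ be the valuation ring of $K$, with residue field $k$. The valuation $v_0$ is defined by a component of the special fiber in a normal $R$-model of $\cS_K$. Replace $K$ by a finite extension, normalize, and shrink. We may then assume that the model $\cU$ is smooth over $R$, that its special fiber $\cU_k$ is geometrically irreducible, and that $x,y,z$ are regular on $\cU$.

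From now on, $v$ denotes the order of vanishing along the special fiber of $\cU\times_R\dots\times_R\cU$, with $n$ factors. The relative logarithmic lattice is given by the relative cotangent bundle, so the relative orders of the $\omega_i$ add up. By \eqref{eqn: one factor}, we again have $v(\Theta)\leq 0$. Since $v(\Omega_{B^c})\geq 0$, formula \eqref{eqn: Theta} gives
\begin{equation}\label{eqn: false}
v(dp)\leq v(J).
\end{equation}

The functions $x,y,z$ are constant on $\cU_k$. Otherwise the reductions of the $p_i$ would be distinct. Then some $\Delta_B$ would be a unit, the center of $v$ would be a smooth point of the fiber power of $\cS$, and $v(\Theta)$ would be positive.

\subsection{Rescaling the cluster}
We are going to adjoin several independent variables to $K$. Each time, we extend the valuation so that they are units with algebraically independent residues, and we keep the letters $R,k,\cU$ for the base changes. To begin with, let $t$ be a uniformizer multiplied by such a variable $\tau$. We construct integers $w_1\geq w_2\geq w_3>0$ and new coordinates
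\[
z_1=z-f_3,\qquad y_1=y-f_2(z_1),\qquad x_1=x-f_1(y_1,z_1),
\]
with coefficients in $R$, such that $x'=x_1/t^{w_1}$, $y'=y_1/t^{w_2}$ and $z'=z_1/t^{w_3}$ are regular on $\cU$. The weight of a monomial $m$ with respect to $(w_1,w_2,w_3)$ is written $w(m)$.
\begin{enumerate}
\item Let $w_3$ be the largest integer such that all three coordinates are congruent to elements of $R$ modulo $t^{w_3}$. After permuting the coordinates, $z'$ is not constant on $\cU_k$.
\item Let $w_2\leq 30w_3$ be the largest integer such that both $x$ and $y$ are congruent to elements of $R[z_1]$ modulo $t^{w_2}$. If $w_2<30w_3$, then after exchanging $x$ and $y$ if necessary, $y'$ is not a polynomial in $z'$ of weight at most $w_2$ on $\cU_k$.
\item Define $\Sigma$ as in \S\ref{sec: linear systems}, using the functions $y',z'$ on $\cU_k$. Let $w_1$ be the largest integer, not exceeding the weight of the $31$st term of $\Sigma$, such that $x$ is congruent modulo $t^{w_1}$ to an $R$-linear combination of the $m(y_1,z_1)$ with $m\in\Sigma$. Then $w_1\geq w_2$.
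\end{enumerate}

In each step we may discard the terms of weight at least $w_j$ from $f_j$, so that
\[
f_j=\sum_{m\in\Sigma,\;w(m)<w_j}c_{j,m}\,m.
\]
Before going on to the next step, we add $t^{w_j-w(m)}u_{j,m}$ to $c_{j,m}$, where $u_{j,m}$ is a new variable. This preserves the stated properties.

Let $Y$ be the closure of the image of $(x',y',z')\colon\cU_k\to\A^3_k$. It is geometrically irreducible. Put $(a,b,1)=(w_1,w_2,w_3)/w_3$, and use the notation $s,c,N$ of \S\ref{sec: linear systems}. We have $a\leq c$, and $b=30$ forces $a=c=30$. If $a<c$, the maximality of $w_2$ and $w_1$ shows that $Y$ is nondegenerate. So Proposition \ref{prop: good} applies over $\bar k$.

For fixed bounds on the weights, being a basis of a good space is a Zariski-open condition on $(h_1,\dots,h_{31})$. Since $\C$-points are dense in an affine space over $\bar k$, we may take the $h_j$ to have complex coefficients. Let $p'_i$ be the point $(x',y',z')$ on the $i$th factor, and put $\Delta'=\det(h_j(p'_i))$. Each $t^{w(h_j)}h_j(x',y',z')$ is a polynomial in $x,y,z$ with coefficients in $R$. Therefore
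\begin{equation}\label{eqn: bound on J}
v(J)\leq w_3\sum_j\wt h_j+v(\Delta').
\end{equation}

\subsection{Two estimates}\label{sec: estimate}
Write $dp'=d^3p'_1\wedge\dots\wedge d^3p'_n$.

\begin{lemma}\label{lemma: volume}
One has $v(dp)\geq w_3(ns-N)+v(\dlog t\wedge dp')$. In particular, $t$ and the coordinates of the $p'_i$ are algebraically independent.
\end{lemma}

\begin{proof}
Let $dc$ be the product of all the $dc_{j,m}$. The change of coordinates is triangular, and so
\[
dc\wedge\dlog t\wedge dp=t^{w_3ns}\,dc\wedge\dlog t\wedge dp'.
\]
The form $dp$ does not involve the adjoined variables, and the $c_{j,m}$ depend on them in a triangular way. Hence the coefficient of $\dlog\tau\wedge\bigwedge\dlog u_{j,m}$ on the left is a unit times $t^{w_3N}dp$. The left side therefore has order at most $v(dp)+w_3N$. On the right, $v(dc)\geq 0$ because the $c_{j,m}$ lie in $R$.
\end{proof}

\begin{lemma}\label{lemma: chain}
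One has $v(\dlog t\wedge dp')\geq v(\Delta')$.
\end{lemma}

\begin{proof}
Let $K_i=\C(t,p'_1,\dots,p'_i)$, with valuation ring $R_i$. By \S\ref{sec: orders},
\[
v(\dlog t\wedge dp')=\sum_{i=1}^nv(d^3p'_i\mid K_{i-1}).
\]
Let $V$ be the complex span of the $h_j$. We perform Gaussian elimination on the matrix $(h_j(p'_i))$, one point at a time, always using an entry of smallest value as the pivot. This gives elements $g_i\in V\otimes_\C R_{i-1}$ with nonzero reductions $\bar g_i$, such that
\[
\Delta'=\pm\prod_{i=1}^ng_i(p'_i).
\]

The coefficients of $\bar g_i$ lie in the function field $\kappa$ of $\cU_k^{\,i-1}$. The reduction of $p'_i$ comes from the next factor, and so it is the generic point of $Y_\kappa$. This is where the independence of the points is used. The projectivization of $V$ is disjoint from that of $\cB$, and remains so over any field extension. Thus $\bar g_i$ defines a log canonical divisor at the generic point of $Y_\kappa$. The same is then true at the center of $v$ in the special fiber of $\A^3_{R_{i-1}}$.

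By inversion of adjunction \cite{Kaw}, the sum of the special fiber and the divisor of $g_i$ is log canonical at that center. The log discrepancy of $v$ for this pair is $v(d^3p'_i\mid K_{i-1})-v(g_i(p'_i))$, which is therefore nonnegative. Now sum over $i$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm: lct}]
For $n=31$, the two lemmas, together with \eqref{eqn: bound on J} and \eqref{eqn: gain}, give
\[
v(dp)-v(J)\geq w_3\Bigl(\sum_{j=1}^{31}(s-\wt h_j)-N\Bigr)>0.
\]
This contradicts \eqref{eqn: false}, and so $\lct(J_{31})>1$. For $n<31$, Laplace expansion shows that $J_{31}$ is contained in the ideal generated by $J_n$. Hence $\lct(J_n)\geq\lct(J_{31})>1$.

For the converse, let $v$ be the order of vanishing along the small diagonal, so that $v(dp)=3(n-1)$. Since $J_n$ is invariant under translations, $v(J_n)$ is the smallest sum of the degrees of $n$ distinct monomials. For $n=32$, this is
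\[
3\cdot 1+6\cdot 2+10\cdot 3+12\cdot 4=93=3(32-1).
\]
Every further monomial adds at least four. So \eqref{eqn: goal} fails for all $n\geq 32$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Part (2) follows from Theorems \ref{thm: criterion} and \ref{thm: lct}. A variety with rational singularities is Cohen-Macaulay, and if its canonical sheaf is invertible, it is Gorenstein and canonical. This proves (1) for $X=\A^3$. In general, every finite subset of $X$ has a neighborhood with an \'etale morphism to $\A^3$ that is injective on the subset. The smoothable component of $\Hilb^n(X)$ is therefore \'etale locally isomorphic to $H$, and all the properties in (1) are \'etale local.
\end{proof}

\end{document}
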